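\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\zz}{\mathbb Z}
\newcommand{\qq}{\mathbb Q}
\newcommand{\rr}{\mathbb R}
\newcommand{\cc}{\mathbb C}
\newcommand{\cald}{\mathcal D}
\newcommand{\cale}{\mathcal E}
\newcommand{\cali}{\mathcal I}
\newcommand{\calk}{\mathcal K}
\newcommand{\calu}{\mathcal U}
\newcommand{\fs}{\mathfrak s}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\symp}{Symp}

\begin{document}

\title{From double fibers to symplectic mapping classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that squared Dehn twists need not generate the smoothly trivial symplectic mapping class group of a minimal simply-connected $4$-manifold. On an elliptic surface with $p_g=1$ and one double fiber, this group is infinitely generated modulo squared Dehn twists for every K\"ahler class outside a countable union of planes.
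\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
Let $Y$ be an elliptic K3 surface, projective or not, and let $\pi\colon X\to\mathbb{CP}^1$ be the result of a logarithmic transform of multiplicity $2$ along a smooth fiber of $Y$. Then $X$ is a minimal simply-connected K\"ahler surface with
\[
p_g(X)=1,\quad b^+(X)=3,\quad b^-(X)=19.
\]
Its canonical divisor is the reduced double fiber. The canonical class $K$ is primitive, $K^2=0$, and a general fiber has class $2K$. See \cite[Ch.\,V]{BHPV} and \cite[Ch.\,II]{FM}. Let $\omega$ be a K\"ahler form on $X$, put $a=[\omega]$, and assume that
\begin{equation}\label{eq:assumption}
\frac{2a}{a\cdot K}\notin H^2(X;\zz)+\rr K.
\end{equation}
Consider the subgroups
\[
\calk(X,\omega)\subset\cali(X,\omega)\subset\pi_0\symp(X,\omega),
\]
where the symplectic Torelli group $\cali$ consists of the classes acting trivially on homology, and $\calk$ consists of the classes smoothly isotopic to the identity. For every Lagrangian sphere $L$, the squared Dehn twist $\tau_L^2$ belongs to $\calk$ (see \cite{Sei}). Our main result is as follows.

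\begin{theorem}\label{thm:main}
If \eqref{eq:assumption} holds, there is a homomorphism from $\cali(X,\omega)$ to a free abelian group which vanishes on all squared Dehn twists and maps $\calk(X,\omega)$ onto a subgroup of infinite rank. In particular, neither $\calk(X,\omega)$ nor $\cali(X,\omega)$ is generated by squared Dehn twists together with finitely many other elements.
\end{theorem}

Examples are plentiful. The K\"ahler cone of $X$ has dimension $20$, and \eqref{eq:assumption} excludes only countably many $2$-planes. It also holds for suitable ample classes on suitable projective $X$; see the end of \S\,\ref{sec:proof}. At the other extreme, suppose that $H^{2,0}\oplus H^{0,2}$ contains no non-zero integral class, as is the case for a very general $X$. Then almost every K\"ahler class is injective as a map $H_2(X;\zz)\to\rr$. Such a class satisfies \eqref{eq:assumption}, allows no $(-2)$-class of zero area, and forces all symplectomorphisms to act trivially on homology. This gives:

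\begin{corollary}\label{cor:generic}
If $[\omega]\colon H_2(X;\zz)\to\rr$ is injective, then $(X,\omega)$ contains no Lagrangian spheres, and yet neither $\calk(X,\omega)$ nor $\pi_0\symp(X,\omega)$ is finitely generated.
\end{corollary}

The symplectomorphisms we need are indexed by a subset of
\[
\cale=\{e\in H^2(X;\zz)\ |\ e\cdot K=1,\ e^2=-1\},
\]
the set of classes with the numerical invariants of a $(-1)$-torus. The subset is
\[
\cale_a=\{e\in\cale\ |\ -\tfrac12\,a\cdot K<a\cdot e<0\}.
\]
For each $e\in\cale_a$ we find a disk of complex structures on $X$ such that $e$ is effective at the center and nowhere else. The class $a$ cannot tame the central structure, but it does tame those on the boundary. The resulting loop of cohomologous forms gives, by Moser's theorem, an element $\varphi_e\in\calk(X,\omega)$. This is a version of the elliptic twist of Shevchishin and Smirnov \cite{ShSm}.

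To detect $\varphi_e$, we count Seiberg-Witten monopoles on a mapping torus while the perturbation travels from Taubes' perturbation for $-\omega$ to that for $\omega$. The count is well defined if there are no monopoles at either end. The use of family invariants for loops of symplectic forms goes back to Kronheimer \cite{K}. The idea of combining the vanishing theorems for $\omega$ and $-\omega$ is due to Smirnov \cite{Sm2}, who applied it to K3 surfaces and classes of zero area. On our surface, area can account for only one of the two ends, because $a\cdot K>0$. The other end is handled by the nefness of $K$ and the equality $K\cdot(K-e)=-1$. Both reasons for vanishing are stable under perturbation of $\omega$, which is why Theorem \ref{thm:main} applies to generic forms.

Donaldson asked whether the symplectic Torelli group of a closed simply-connected symplectic $4$-manifold is generated by squared Dehn twists (see \cite{KLMM}). Li, Li and Wu \cite{LLW} proved that it is for positive rational surfaces. Konno, Lin, Mukherjee and Mu\~noz-Ech\'aniz \cite{KLMM} found counterexamples, and You and Zhang \cite{YZ} found more. Those symplectomorphisms lie in $\cali-\calk$: they are already non-trivial as diffeomorphisms, so they do not decide whether squared twists generate $\calk$. The examples of \cite{ShSm} do lie in $\calk$, but they live on a blown-up ruled surface with infinite fundamental group. Infinite generation was proved for K3 surfaces by Sheridan and Smith \cite{SS}, Smirnov \cite{Sm2}, and Mu\~noz-Ech\'aniz \cite{ME}. There it comes from Lagrangian spheres, and so requires special cohomology classes.

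As far as we know, Theorem \ref{thm:main} gives the first minimal simply-connected manifold for which Donaldson's question has a negative answer within $\calk$. The method says nothing about that question for K3 surfaces or for surfaces of general type.

\section{Family Seiberg-Witten counts}\label{sec:family}
We refer to \cite{Mor} for the Seiberg-Witten equations and to \cite{LL} for their family version. For $e\in\cale$, let $\fs_e$ be the spin$^{\cc}$ structure on $X$ with $c_1(\fs_e)=2e-K$. Given a metric $g$ and a $g$-self-dual form $\eta$, a monopole for $\fs_e$ is a solution of
\[
D_A\psi=0,\qquad F_A^+=\sigma(\psi)+i\eta.
\]
The moduli space has expected dimension $e^2-K\cdot e=-2$. Let $H_g\subset H^2(X;\rr)$ be the space of harmonic self-dual forms, and let $\langle\,\cdot\,\rangle_g$ denote orthogonal projection onto it. Set:
\[
\xi(g,\eta)=-\langle\eta+2\pi c_1(\fs_e)\rangle_g\in H_g.
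\]
Reducible monopoles exist precisely when $\xi=0$.

Because $b^+=3$, counts over a two-dimensional base depend on a chamber, which we now fix. Choose real classes $b_1,b_2$ that are orthogonal to $K$ and span a positive-definite plane, and put
\[
w(\xi)=(\xi\cdot K,\ \xi\cdot b_1,\ \xi\cdot b_2)\in\rr^3.
\]
The span of $K,b_1,b_2$ is three-dimensional and contains no vector of negative square. Hence $w$ restricts to an isomorphism on every maximal positive-definite subspace; we use it to orient these subspaces. Call $(g,\eta)$ \emph{admissible} if $w(\xi)$ does not lie on the ray $\{(0,0,t)\,|\,t\le0\}$. For each $g$, the admissible perturbations form a contractible set. Every pair with $\xi\cdot K\ne0$ is admissible.

All our bundles with fiber $X$ will have trivial monodromy on $H^2(X;\zz)$ and a base homotopy equivalent to a graph, so $\fs_e$ extends to the vertical tangent bundle. Suppose the base $B$ is a compact oriented surface. Take a family of pairs $(g,\eta)$ with $\xi\neq0$ everywhere and with no monopoles over $\partial B$. After a small perturbation, the parameterized moduli space is a finite set of signed points; their sum is the \emph{count} of the family. We will use three standard facts.

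\begin{enumerate}
\item[(F1)] If a family with $\xi\ne0$ is given over a compact oriented $3$-manifold, possibly with corners, the total count over its boundary is zero.
\item[(F2)] For a disk $\Delta$ with fixed boundary data, the count depends only on the homotopy class of $w(\xi)\colon\Delta\to\rr^3-\{0\}$ relative to $\partial\Delta$. This follows from (F1), as $(g,\eta)\mapsto w(\xi)$ is a fibration with contractible fibers. In particular, all admissible fillings have the same count.
\item[(F3)] For a compact family of pairs $(g,\eta)$, only finitely many $e\in\cale$ admit a monopole. Indeed, the Weitzenb\"ock formula bounds $F_A^+$ independently of $e$, while $c_1(\fs_e)^2=-8$ is fixed.
\end{enumerate}

Let $\omega$ now be any symplectic form on $X$ inducing the given orientation, and let $J$ be a compatible almost-complex structure. The pair $(\omega,J)$ determines a metric, a canonical spin$^{\cc}$ structure, and a canonical connection $A_0$ on its determinant line. Taubes' perturbation $\eta_r(\omega,J)$ is given by
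\[
i\,\eta_r(\omega,J)=F_{A_0}^+-i\,r\,\omega .
\]
The pair $(-\omega,-J)$ has the same metric and the same orientation. Suppose that $\omega$ has canonical class $K$, and abbreviate $\eta_r^{\pm}=\eta_r(\pm\omega,\pm J)$. Then
\begin{equation}\label{eq:xi}
\xi(g,\eta_r^+)=r[\omega]-4\pi\langle e\rangle_g,\qquad
\xi(g,\eta_r^-)=-r[\omega]+4\pi\langle K-e\rangle_g .
\end{equation}
If $[\omega]\cdot K>0$, both perturbations are therefore admissible for large $r$.

\section{Seiberg-Witten for K\"ahler disks}\label{sec:kahler}
Let $J$ be a complex structure on $X$ with canonical class $K$, and let $\kappa$ be a K\"ahler form for $J$. Let $L$ be the smooth line bundle with $c_1(L)=e$. A configuration for $\fs_e$ is a triple $(B,\ell,\beta)$, where $B$ is a unitary connection on $L$, $\ell\in\Omega^0(L)$, and $\beta\in\Omega^{0,2}(L)$. The perturbation $\eta_r(\kappa,J)$ has type $(1,1)$, and the monopole equations consist of
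\begin{equation}\label{eq:kahler}
\dbar_B\ell+\dbar_B^*\beta=0,\qquad F_B^{0,2}=\tfrac14\,\bar\ell\beta,
\end{equation}
and one real equation for the $\kappa$-component of the curvature.

\begin{theorem}[{\cite[Ch.\,7]{Mor}, \cite[Th.\,2.1]{FM3}}]\label{thm:divisors}
Let $r$ be large; one bound works for a compact family of pairs $(\kappa,J)$. Then every monopole has $\beta=0$ and $\ell\neq0$, and taking the zero divisor of $\ell$ identifies the moduli space with the set of effective divisors in the class $e$. Since $b_1(X)=0$, the Zariski tangent space at $(B,\ell,0)$ is $H^0(L)/\cc\ell$.
\end{theorem}

The next lemma is a case of Kronheimer's computation \cite{K}. Our proof is a short form of the transversality argument in \cite[\S\S\,3, 6]{Sm1}; note that the divisor need not be smooth.

\begin{lemma}\label{lem:kronheimer}
Let $\Delta\subset\cc$ be a disk centered at $0$. Let $(\kappa_c,J_c)$, $c\in\Delta$, be a smooth family of K\"ahler structures, with a smooth family of holomorphic $2$-forms $\Omega_c$ such that $[\Omega_c]\cdot e=c$. Suppose $(X,J_0)$ contains exactly one effective divisor in the class $e$. Then the count of the family $\eta_r(\kappa_c,J_c)$ is $\pm1$ for large $r$.
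\end{lemma}

\begin{proof}
For $c\ne0$ the class $e$ is not of type $(1,1)$. So the parameterized moduli space is a single point $(B,\ell,0)$, lying over $c=0$. The parameterized problem has index zero, and we must show that its linearization has no kernel modulo gauge.

Let $(\dot c,\dot B,\dot\ell,\dot\beta)$ solve the linearized equations. Denote by $\gamma$ and $\Phi$ the total first variations of $\dbar_B\ell$ and $F_B^{0,2}$, including the contribution of the varying complex structure. The identity $\dbar_B\dbar_B\ell=F_B^{0,2}\ell$ holds for every $J_c$ and every configuration. At our monopole both $\dbar_B\ell$ and $F_B^{0,2}$ vanish, so differentiating the identity gives $\dbar_B\gamma=\Phi\ell$. Linearizing \eqref{eq:kahler} gives $\gamma=-\dbar_B^*\dot\beta$ and $\Phi=\frac14\bar\ell\dot\beta$. Hence
\[
\dbar_B\dbar_B^*\dot\beta+\tfrac14|\ell|^2\dot\beta=0 .
\]
Pairing with $\dot\beta$ and integrating, we get $\dot\beta=0$, and so $\Phi=0$. On the other hand,
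\[
\int_XF_B^{0,2}\wedge\Omega_c=\int_XF_B\wedge\Omega_c=-2\pi i\,c
\]
for every connection $B$, with types taken with respect to $J_c$. Differentiating gives $-2\pi i\,\dot c=\int_X\Phi\wedge\Omega_0=0$. Thus our solution lies in the Zariski tangent space for the fixed structure $J_0$. That space is zero by Theorem \ref{thm:divisors}.
\end{proof}

\section{Seiberg-Witten for symplectic mapping tori}\label{sec:tori}
By a $J$-curve we mean a finite union of closed irreducible $J$-holomorphic curves with positive multiplicities.

\begin{theorem}[Taubes, \cite{T1,T2,T3}]\label{thm:taubes}
Consider a compact smooth family of compatible pairs $(\omega,J)$ on $X$. Twist the canonical spin$^{\cc}$ structure by a class $\varepsilon\neq0$, and perturb the equations by $\eta_r(\omega,J)$.
\begin{enumerate}
\item[(a)] There is $r_0>0$, independent of $\varepsilon$, such that no monopoles exist when $r\geq r_0$ and $[\omega]\cdot\varepsilon<0$.
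\item[(b)] If monopoles exist for a sequence $(\omega_n,J_n,r_n)$ with $(\omega_n,J_n)\to(\omega,J)$ and $r_n\to\infty$, then $\varepsilon$ is represented by a $J$-curve.
\item[(c)] As $b^+(X)>1$, a non-zero canonical class is represented by a $J$-curve for every compatible $J$.
\end{enumerate}
\end{theorem}

Taubes states (a) and (b) for a fixed pair. The constants in his estimates are uniform over compact families of pairs, which gives the form above; compare \cite[\S\,2.3]{LL}. For the rest of this section, all symplectic forms denoted by $\omega$, with or without indices, have canonical class $K$. By (c), they satisfy $[\omega]\cdot K>0$.

\begin{lemma}\label{lem:nef}
Let $e\in\cale$. For any compact family of compatible pairs $(\omega,J)$, there are no monopoles for $\fs_e$ with perturbation $\eta_r^-$ once $r$ is large. No assumption on $[\omega]\cdot e$ is needed.
\end{lemma}

\begin{proof}
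We first recall why $K\cdot C\ge0$ for every irreducible $J$-curve $C$. Suppose $K\cdot C<0$. By Theorem \ref{thm:taubes}(c) and positivity of intersections, $C$ is a component of a canonical curve and $C^2<0$. The adjunction inequality \cite{McD} says that $C^2+K\cdot C\ge-2$, with equality only for embedded spheres. So $C$ is an embedded $(-1)$-sphere. But a minimal K\"ahler surface with $p_g>0$ contains no smoothly embedded $(-1)$-sphere \cite{FM2}.

The canonical spin$^{\cc}$ structure of $(-\omega,-J)$ has Chern class $K$, so $\fs_e$ is its twist by $\varepsilon=e-K$. If the lemma failed, Theorem \ref{thm:taubes}(b) would give a $(-J)$-curve in the class $e-K$ for some $J$ in the family. With its orientation reversed, this is a $J$-curve in the class $K-e$. That is impossible, because $K\cdot(K-e)=-1$.
\end{proof}

Fix $e\in\cale$. Consider a bundle over $S^1$ with fiber $X$ and trivial monodromy on cohomology, equipped with fiberwise symplectic forms $\omega_s$ such that $[\omega_s]\cdot e<0$. Choose compatible structures $J_s$ and a large $r$. Pull the bundle back to $S^1\times[-1,1]$, and choose an admissible family of perturbations equal to $\eta_r^\pm$ over $S^1\times\{\pm1\}$. By Theorem \ref{thm:taubes}(a) and Lemma \ref{lem:nef}, there are no monopoles over the boundary. Let $q_e\in\zz$ be the count of this family.

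Both vanishing results apply to compact homotopies of the data, and the admissible perturbations form contractible sets. By (F1), the number $q_e$ is therefore independent of the choices. For the same reason, it is unchanged by any deformation of the forms $\omega_s$ that keeps $[\omega_s]\cdot e<0$. When $[\omega]\cdot e<0$ and $\varphi\in\cali(X,\omega)$, we write $q_e(\varphi)$ for the invariant of the mapping torus of $\varphi$.

\begin{lemma}\label{lem:hom}
The map $q_e\colon\cali(X,\omega)\to\zz$ is a homomorphism, and $q_e(\tau_L^2)=0$ for every Lagrangian sphere $L$.
\end{lemma}

\begin{proof}
The mapping tori of $\varphi$, $\varphi'$ and $\varphi\varphi'$, the last with reversed orientation, bound a bundle with fiber $(X,\omega)$ over a pair of pants $P$. Choose an admissible family over $P\times[-1,1]$ equal to $\eta_r^\pm$ over $P\times\{\pm1\}$. These two faces carry no monopoles, so (F1) gives $q_e(\varphi\varphi')=q_e(\varphi)+q_e(\varphi')$.

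Seidel \cite[\S\,1]{Sei} constructs smooth families of symplectic forms $\omega^t$ and maps $\varphi^t\in\symp(X,\omega^t)$, for small $t\geq0$, such that $(\omega^0,\varphi^0)=(\omega,\tau_L^2)$ and $\varphi^t$ is isotopic to the identity in $\symp(X,\omega^t)$ whenever $t>0$. The inequality $[\omega^t]\cdot e<0$ persists for small $t$. Hence $q_e(\tau_L^2)=q_e(\varphi^t)=0$.
\end{proof}

Now let $\{\omega_s\}_{s\in S^1}$ be a loop of symplectic forms in the class $a$, based at $\omega$. By Moser's theorem, $X\times S^1$ with these forms is isomorphic to the mapping torus of some $\varphi\in\calk(X,\omega)$. For $e\in\cale$ with $a\cdot e<0$, let $Q_e$ be the count of an admissible disk with boundary data $\eta_r(\omega_s,J_s)$, where $r$ is large. This is Kronheimer's invariant of the loop, taken in our chamber.

\begin{lemma}\label{lem:disk}
If the loop $\{\omega_s\}$ bounds a disk of symplectic forms, not necessarily cohomologous, then $q_e(\varphi)=\pm Q_e$.
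\end{lemma}

\begin{proof}
Extend $J_s$ compatibly over the disk $\Delta$. Choose an admissible family over $\Delta\times[-1,1]$ equal to $\eta_r^\pm$ over $\Delta\times\{\pm1\}$. Up to orientation, the side contributes $q_e(\varphi)$ and the top contributes $Q_e$. The bottom contributes nothing, by Lemma \ref{lem:nef}. Apply (F1).
\end{proof}

Finiteness statements like the next one appear in \cite{Sm2,ME}. Here we also have to keep track of the chamber.

\begin{lemma}\label{lem:finite}
For a fixed loop $\{\omega_s\}$, only finitely many of the numbers $Q_e$ are non-zero.
\end{lemma}

\begin{proof}
Take $r_0$ from Theorem \ref{thm:taubes}(a). Extend the metrics and the perturbations $\eta_{r_0}(\omega_s,J_s)$ over a disk $\Delta$, independently of $e$. For a maximal positive-definite subspace $H$, let $e_H$ be the projection of $e$ to $H$. At $z\in\Delta$ we have
\[
\xi(z)=\zeta(z)-4\pi\,e_{H(z)},\qquad H(z)=H_{g_z},\quad \zeta(z)\in H(z),
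\]
where $\zeta$ does not depend on $e$. On $\partial\Delta$ we have $a\in H(z)$ and, by \eqref{eq:xi}, $\zeta(z)=r_0a$.

The space of pairs $(H,\zeta)$ with $\zeta\in H$ is contractible, and so is its subspace $Z$ defined by $\zeta=r_0a$. Fix a homotopy $(H_t,\zeta_t)$, relative to $\partial\Delta$, from $(H,\zeta)$ to a map into $Z$. The Euclidean norms $|x|_H^2=2x_H^2-x^2$ are uniformly equivalent along this compact homotopy, and $|e|_H^2=2e_H^2+1$. Together with (F3), this shows that all but finitely many $e\in\cale$ have two properties: there are no monopoles over $\Delta$, and $\zeta_t-4\pi e_{H_t}$ never vanishes.

Take such an $e$ with $a\cdot e<0$. Enlarge $\Delta$ by a collar on which $r$ increases from $r_0$ to a large number $R$. The collar carries no monopoles, so the enlarged disk has count zero. Our homotopy deforms its map $\xi$, through non-zero vectors and relative to the boundary, to a map of the form
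\[
z\mapsto r(z)\,a-4\pi\,e_{H'(z)},\qquad a\in H'(z),\quad r_0\le r(z)\le R .
\]
The pairing of this vector with $a$ is $r(z)\,a^2-4\pi\,a\cdot e>0$. We may thus raise $r(z)$ to the constant $R$ without meeting zero. For large $R$, the resulting vectors pair positively with $K$. So $w(\xi)$ is homotopic to the map of an admissible filling, and (F2) gives $Q_e=0$.
\end{proof}

\section{The period map}\label{sec:period}
We return to the K\"ahler form $\omega$ of Theorem \ref{thm:main}, and rescale it so that $a\cdot K=1$. Let $\cald$ be the connected component of
\[
\{\Omega\in\mathbb P(H^2(X;\cc))\ |\ \Omega\cdot K=0,\ \Omega^2=0,\ \Omega\cdot\bar\Omega>0\}
\]
that contains the period of $X$. It is fibered by the affine lines $\{\Omega+cK\}_{c\in\cc}$ over a period domain for $K^\perp/K$. Call $\Omega\in\cald$ \emph{generic} if the only integral classes orthogonal to it are the multiples of $K$. The non-generic points form a countable union of complex hypersurfaces.

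Motion along the affine lines is realized by the Tate-Shafarevich twist, which we use in the form given by Verbitsky \cite{V}. Let $\Omega$ be a holomorphic $2$-form on $X$. Let $\mu$ be a $2$-form on $\mathbb{CP}^1$ of integral $\frac12$, supported away from the image of the double fiber, and set:
\begin{equation}\label{eq:twist}
\Omega_c=\Omega+c\,\pi^*\mu,\qquad [\Omega_c]=[\Omega]+cK .
\end{equation}
This form is closed, $\Omega_c^2=0$, and $\Omega_c\wedge\bar\Omega_c=\Omega\wedge\bar\Omega$. Away from the double fiber it is therefore the holomorphic volume form of a unique complex structure, which agrees with the original one near that fiber. We obtain a complex structure on $X$ for each $c$. The map $\pi$ stays holomorphic, since $\Omega_c\wedge\pi^*dt=0$ for a local coordinate $t$ on the base. In particular, $K$ stays nef. As $b_1=0$, all these surfaces are K\"ahler, with $p_g=1$ and $\chi(\mathcal O)=2$.

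\begin{lemma}\label{lem:path}
Let $\{\Omega_s\}_{s\in[0,1]}$ be a smooth path in $\cald$ which starts at the period of $X$ and is generic for $s>0$. Then it is the path of periods of a smooth family of complex structures on $X$ starting at the given one. Each member is a twist \eqref{eq:twist} of a surface as in \S\,\ref{sec:intro}.
\end{lemma}

\begin{proof}
Let $F$ be the fiber class of $Y$, and let $V$ be the complement of the double fiber in $X$. It is also the complement of a fiber in $Y$. The group $H_2(V;\qq)$ surjects onto both $K^\perp$ and $F^\perp$. Dividing by the radical of the intersection form, we obtain an isometry
\begin{equation}\label{eq:isometry}
K^\perp/K\cong F^\perp/F\qquad\text{over }\qq .
\end{equation}
The gluing map of the logarithmic transform is a fiberwise translation over the base change $t=u^2$. It takes a $2$-form $h(t)\,dt\wedge dz$ to $2u\,h(u^2)\,du\wedge dz$. So the holomorphic $2$-form of $Y$, restricted to $V$, extends to that of $X$. Hence \eqref{eq:isometry} matches the period of $X$ modulo $K$ with the period of $Y$ modulo $F$.

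Use \eqref{eq:isometry} to lift $\Omega_s\bmod K$ to a smooth path of K3 periods orthogonal to $F$, starting at the period of $Y$. Add $s\,c_0F$ to this path, for a general $c_0\in\cc$. Then, for $s>0$, the only integral classes orthogonal to the period are the multiples of $F$.

On a component of the moduli space of marked K3 surfaces, the period map is a surjective local isomorphism, and it is one-to-one over periods orthogonal to no $(-2)$-class \cite[Ch.\,7]{Huy}. So our path lifts to a smooth family $Y_s$ with $Y_0=Y$. For $s>0$, Riemann-Roch and the equality $\operatorname{Pic}Y_s=\zz F$ show that $|F|$ is an elliptic pencil. Since $h^0(F)=2$ for all $s$, these pencils vary smoothly.

Choose a smooth path of regular fibers starting at the given one, and perform the logarithmic transform along them. We get a smooth family of complex structures on $X$. By the first paragraph, their periods are $\Omega_s+c(s)K$ for a smooth function $c$ with $c(0)=0$. It remains to twist by $-c(s)$.
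\end{proof}

For $\Omega\in\cald$, let $a_\Omega$ be the $(1,1)$-part of $a$, so that
\[
a_\Omega^2=a^2-\frac{2\,|a\cdot\Omega|^2}{\Omega\cdot\bar\Omega}.
\]
Set $\calu=\{\Omega\in\cald\ |\ a_\Omega^2>0\}$. This open set contains the period of $X$. Because $a\cdot K\ne0$, it meets each line $\{\Omega+cK\}$ in a non-empty open disk. Hence $\calu$ is connected.

\begin{lemma}\label{lem:tame}
Let $J$ be one of the complex structures above, with generic period $\Omega\in\calu$. Then $a_\Omega$ is a K\"ahler class, and $J$ is tamed by a symplectic form in the class $a$.
\end{lemma}

\begin{proof}
We have $a_\Omega^2>0$ and $a_\Omega\cdot K=1$. As $K$ is an effective class of square zero, $a_\Omega$ lies in the component of the positive cone of $H^{1,1}$ that contains the K\"ahler classes. Every curve has class a positive multiple of $K$, so $a_\Omega$ is positive on all curves. By the theorem of Buchdahl and Lamari \cite{Bu,La}, a $(1,1)$-class with these properties contains a K\"ahler form $\kappa'$. Let $\theta$ be the real part of a holomorphic $2$-form with $[\theta]=a-a_\Omega$. Then $\kappa'+\lambda\theta$ tames $J$ for every $\lambda\in\rr$; take $\lambda=1$.
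\end{proof}

The class $K$ is primitive and characteristic, so there is a class of odd square which pairs to $1$ with $K$. Adding a multiple of $K$ gives an element of $\cale$. For any $e\in\cale$, the plane spanned by $e$ and $K$ is unimodular. Its orthogonal complement $N_e$ is an even unimodular lattice of signature $(2,18)$.

\begin{lemma}\label{lem:center}
For each $e\in\cale_a$ there is a point $\Omega\in\calu$ whose integral orthogonal complement is $\zz e\oplus\zz K$.
\end{lemma}

\begin{proof}
Write $a=a'+a''$, with $a'\in\rr e\oplus\rr K$ and $a''\in N_e\otimes\rr$. Then
\[
a'=e+(1+a\cdot e)K,\qquad (a')^2=1+2\,a\cdot e>0 .
\]
A point $\Omega\in\cald$ lying in $\mathbb P(N_e\otimes\cc)$ is the same as a positive-definite plane $\Pi\subset N_e\otimes\rr$, suitably oriented. If $a''_\Pi$ is the projection of $a''$ to $\Pi$, then $a_\Omega^2=a^2-(a''_\Pi)^2$. The infimum of $(a''_\Pi)^2$ over all $\Pi$ is $\max\{(a'')^2,0\}$. So the supremum of $a_\Omega^2$ is $\min\{(a')^2,a^2\}$, which is positive. Thus a non-empty open set of planes gives points of $\calu$. Choose one that is orthogonal to no non-zero element of $N_e$.
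\end{proof}

\begin{lemma}\label{lem:one-divisor}
Let $e\in\cale$, and let $J$ be a twist \eqref{eq:twist} of a surface as in \S\,\ref{sec:intro}, with N\'eron-Severi group $\zz e\oplus\zz K$. Then $(X,J)$ contains exactly one effective divisor in the class $e$.
\end{lemma}

\begin{proof}
Since $K$ is nef and $K\cdot(K-e)<0$, Serre duality gives $h^2(e)=0$. Riemann-Roch then gives $h^0(e)\ge2+\frac12(e^2-K\cdot e)=1$.

Let $D$ be an effective divisor in the class $e$. As $D\cdot K=1$, it has exactly one component $C$ with $C\cdot K>0$, and $C$ has multiplicity one. The classes of the other components are positive multiples of $K$. So $[C]=e-kK$ with $k\geq0$. By adjunction, $-2\le C^2+K\cdot C=-2k$, and hence $k\le1$.

If $D'$ is another such divisor, with corresponding $C'$ and $k'$, then $C\cdot C'=-1-k-k'<0$. Therefore $C=C'$. The residual divisors $D-C$ and $D'-C$ are both zero or both canonical. Since $p_g=1$, they are equal.
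\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
We keep the normalization $a\cdot K=1$. Assumption \eqref{eq:assumption} enters only through the following lemma.

\begin{lemma}\label{lem:infinite}
The set $\cale_a$ is infinite.
\end{lemma}

\begin{proof}
Fix $e\in\cale$ and put $N=N_e$. For $x\in N$, the class $e_x=e+x-\frac12x^2K$ belongs to $\cale$, and
\[
a\cdot e_x=a\cdot e+a\cdot x-\tfrac12x^2 .
\]
We need this number to lie in $(-\frac12,0)$ for infinitely many $x$. Assumption \eqref{eq:assumption} says that $a\cdot N\not\subset\frac12\zz$. Recall that $N\cong U^2\oplus E_8(-1)^2$, where $U$ is the hyperbolic plane, and that the isometry group of $N$ is transitive on primitive vectors of a given square \cite{Wall}.

Suppose first that $a\cdot N\subset\qq$. Then $a\cdot N+\zz=\frac1m\zz$ with $m\ge3$, so the interval $(-\frac12,0)$ contains a point $t$ of $a\cdot e+\frac1m\zz$. By transitivity, there is a splitting $N=U\oplus N'$ with $a\cdot U=0$. Infinitely many $x'\in N'$ satisfy $a\cdot e+a\cdot x'\equiv t\bmod\zz$. As $U$ represents every even integer, each of them can be completed to a vector $x=x'+x''$, $x''\in U$, with $a\cdot e_x=t$.

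Now suppose that $a\cdot N\not\subset\qq$. The lattice $N$ is spanned by primitive isotropic vectors, so $a\cdot u$ is irrational for one such vector $u$. Choose isotropic vectors $v,v^*\in N$, orthogonal to $u$, with $v\cdot v^*=1$. For at least one $n\in\{0,1\}$, the numbers $a\cdot u$ and $a\cdot v-n$ are linearly independent over $\qq$. Taking $x=ku+lv+nv^*$, we find:
\[
a\cdot e_x=a\cdot e+n\,a\cdot v^*+k\,(a\cdot u)+l\,(a\cdot v-n).
\]
As $k$ and $l$ range over $\zz$, these values are dense in $\rr$.
\end{proof}

Fix $e\in\cale_a$, and let $\Omega$ be given by Lemma \ref{lem:center}. The point $\Omega+cK$ is generic for all but countably many $c$. Write $a_c$ for the $(1,1)$-part of $a$ at this point. Since $e$ has type $(1,1)$ at $c=0$, we have $a_0\cdot e=a\cdot e<0$. Choose a small disk $\Delta=\{|c|\le\rho\}$ such that
\begin{equation}\label{eq:small}
\Omega+cK\in\calu\quad\text{and}\quad a_c\cdot e<0\qquad\text{for all }c\in\Delta,
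\end{equation}
and such that $\Omega+cK$ is generic for all $c\in\partial\Delta$.

Since $\calu$ is connected, it contains a smooth path from the period of $X$ to $\Omega+\rho K$. By general position, we may take the path to be generic except at its initial point. Lemma \ref{lem:path} lifts it to a path of complex structures. Twisting the endpoint by $c-\rho$, we obtain a family $\{J_c\}_{c\in\Delta}$ whose holomorphic $2$-forms satisfy
\[
[\Omega_c]=\Omega+cK,\qquad [\Omega_c]\cdot e=c .
\]
We now build a disk of compatible pairs from $\Delta$ and two collars, and compute its count for $\fs_e$ with the perturbation $\eta_r^+$.

\smallskip
\emph{The disk $\Delta$.} By the stability theorem of Kodaira and Spencer \cite{KS} and a partition of unity on $\Delta$, there is a smooth family of K\"ahler forms $\kappa_c$ for the structures $J_c$. By Lemmas \ref{lem:one-divisor} and \ref{lem:kronheimer}, the count over $\Delta$ is $\pm1$.

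\smallskip
\emph{The first collar.} For $c\in\partial\Delta$, the class $a_c$ is K\"ahler by Lemma \ref{lem:tame}. Choose K\"ahler forms $\kappa'_c\in a_c$ depending smoothly on $c$. To do so, use \cite{KS} locally, correct the class by a small harmonic $(1,1)$-form, and patch. On the first collar, keep $J_c$ fixed and interpolate linearly from $\kappa_c$ to $\kappa'_c$. Here $e$ is not of type $(1,1)$, so there are no monopoles by Theorem \ref{thm:divisors}.

\smallskip
\emph{The second collar.} Let $\theta_c$ be the real part of a multiple of $\Omega_c$, with $[\theta_c]=a-a_c$. On the second collar take the symplectic forms $\kappa'_c+\lambda\theta_c$, $0\le\lambda\le1$, with compatible almost-complex structures equal to $J_c$ at $\lambda=0$. By \eqref{eq:small},
\[
[\kappa'_c+\lambda\theta_c]\cdot e=(1-\lambda)\,a_c\cdot e+\lambda\,a\cdot e<0 .
\]
There are no monopoles here, by Theorem \ref{thm:taubes}(a).

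\smallskip
The outer boundary is the loop $\omega_c=\kappa'_c+\theta_c$ of symplectic forms in the class $a$. It bounds a disk of symplectic forms. That disk is admissible for large $r$ by \eqref{eq:xi}, so $Q_e=\pm1$.

To base the loop at $\omega$, consider the path of complex structures from the given one to $J_\rho$. Each of them is tamed by a form in the class $a$: the first by $\omega$, and the others by Lemma \ref{lem:tame}. Taming is an open and convex condition. A partition of unity therefore gives a path of symplectic forms in the class $a$ from $\omega$ to $\omega_\rho$. Conjugate the loop by this path, and let $\varphi_e\in\calk(X,\omega)$ be the corresponding mapping class. The conjugation is a free homotopy within the class $a$, so it does not change the invariants. Lemmas \ref{lem:disk} and \ref{lem:finite} give
\begin{equation}\label{eq:final}
q_e(\varphi_e)=\pm1,\qquad q_{e'}(\varphi_e)=0\ \text{ for all but finitely many }e'\in\cale_a .
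\end{equation}

Finally, consider
\[
q=(q_e)_{e\in\cale_a}\colon\cali(X,\omega)\to\prod_{e\in\cale_a}\zz .
\]
By Lemma \ref{lem:hom}, this is a homomorphism which vanishes on all squared Dehn twists. The group $\cali(X,\omega)$ is countable, and a countable subgroup of a product of copies of $\zz$ is free abelian \cite{Sp}. So the image of $q$ is free abelian. By \eqref{eq:final}, each vector $q(\varphi_e)$ has finite support, and these supports cover $\cale_a$. If the vectors spanned a group of finite rank, the union of their supports would be finite, contrary to Lemma \ref{lem:infinite}. Hence $q(\calk(X,\omega))$ has infinite rank, and Theorem \ref{thm:main} is proved. \qed

\medskip
We end with the projective examples promised in \S\,\ref{sec:intro}. Take $e\in\cale$ and a primitive $u\in N_e$, and put $y=3e+u$. Start from a complex structure with generic period and twist it so that $y$ becomes of type $(1,1)$. The N\'eron-Severi group then has rank two and contains a class of positive square, so the surface is projective. The nef class $K$ spans a boundary ray of the ample cone, and $y\cdot K=3$. Hence $a=y+nK$ is ample for large $n$. Modulo $\rr K$ we have $2a/(a\cdot K)=2e+\frac23u$, so \eqref{eq:assumption} holds.

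\begin{thebibliography}{99}

\bibitem{BHPV} W. Barth, K. Hulek, C. Peters, A. Van de Ven, \emph{Compact complex surfaces}, 2nd ed., Springer, 2004.

\bibitem{Bu} N. Buchdahl, \emph{On compact K\"ahler surfaces}, Ann. Inst. Fourier \textbf{49} (1999).

\bibitem{FM} R. Friedman, J. Morgan, \emph{Smooth four-manifolds and complex surfaces}, Springer, 1994.

\bibitem{FM2} R. Friedman, J. Morgan, \emph{Algebraic surfaces and Seiberg-Witten invariants}, J. Algebraic Geom. \textbf{6} (1997).

\bibitem{FM3} R. Friedman, J. Morgan, \emph{Obstruction bundles, semiregularity, and Seiberg-Witten invariants}, Comm. Anal. Geom. \textbf{7} (1999).

\bibitem{Huy} D. Huybrechts, \emph{Lectures on K3 surfaces}, Cambridge University Press, 2016.

\bibitem{KS} K. Kodaira, D. Spencer, \emph{On deformations of complex analytic structures, III}, Ann. of Math. \textbf{71} (1960).

\bibitem{KLMM} H. Konno, J. Lin, A. Mukherjee, J. Mu\~noz-Ech\'aniz, \emph{Constraints on Lefschetz fibrations with four-dimensional fibers from Seiberg-Witten theory}, arXiv:2511.00601.

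\bibitem{K} P. Kronheimer, \emph{Some non-trivial families of symplectic structures}, preprint, Harvard University.

\bibitem{La} A. Lamari, \emph{Le c\^one k\"ahl\'erien d'une surface}, J. Math. Pures Appl. \textbf{78} (1999).

\bibitem{LLW} J. Li, T.-J. Li, W. Wu, \emph{Symplectic Torelli groups of rational surfaces}, arXiv:2212.01873.

\bibitem{LL} T.-J. Li, A.-K. Liu, \emph{Family Seiberg-Witten invariants and wall crossing formulas}, Comm. Anal. Geom. \textbf{9} (2001).

\bibitem{McD} D. McDuff, \emph{The local behaviour of holomorphic curves in almost complex 4-manifolds}, J. Differential Geom. \textbf{34} (1991).

\bibitem{Mor} J. Morgan, \emph{The Seiberg-Witten equations and applications to the topology of smooth four-manifolds}, Princeton University Press, 1996.

\bibitem{ME} J. Mu\~noz-Ech\'aniz, \emph{Configurations of Lagrangian spheres in K3 surfaces}, arXiv:2507.15039.

\bibitem{Sei} P. Seidel, \emph{Lectures on four-dimensional Dehn twists}, in Lecture Notes in Math. \textbf{1938}, Springer, 2008.

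\bibitem{SS} N. Sheridan, I. Smith, \emph{Symplectic topology of K3 surfaces via mirror symmetry}, J. Amer. Math. Soc. \textbf{33} (2020).

\bibitem{ShSm} V. Shevchishin, G. Smirnov, \emph{Elliptic diffeomorphisms of symplectic 4-manifolds}, arXiv:1708.01518.

\bibitem{Sm1} G. Smirnov, \emph{From flops to diffeomorphism groups}, arXiv:2002.01233.

\bibitem{Sm2} G. Smirnov, \emph{Symplectic mapping class groups of K3 surfaces and Seiberg-Witten invariants}, arXiv:2102.10811.

\bibitem{Sp} E. Specker, \emph{Additive Gruppen von Folgen ganzer Zahlen}, Portugal. Math. \textbf{9} (1950).

\bibitem{T1} C. H. Taubes, \emph{The Seiberg-Witten invariants and symplectic forms}, Math. Res. Lett. \textbf{1} (1994).

\bibitem{T2} C. H. Taubes, \emph{More constraints on symplectic forms from Seiberg-Witten invariants}, Math. Res. Lett. \textbf{2} (1995).

\bibitem{T3} C. H. Taubes, \emph{SW $\Rightarrow$ Gr: from the Seiberg-Witten equations to pseudo-holomorphic curves}, J. Amer. Math. Soc. \textbf{9} (1996); revised in \emph{Seiberg Witten and Gromov invariants for symplectic 4-manifolds}, International Press, 2000.

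\bibitem{V} M. Verbitsky, \emph{Degenerate twistor spaces for hyperk\"ahler manifolds}, arXiv:1311.5073.

\bibitem{Wall} C. T. C. Wall, \emph{On the orthogonal groups of unimodular quadratic forms}, Math. Ann. \textbf{147} (1962).

\bibitem{YZ} Q. You, Z. Zhang, \emph{Exotic diffeomorphisms and the filling-in problem for complex surfaces}, arXiv:2611.37543.

\end{thebibliography}

\end{document}
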